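\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\title{Exceptional fibers and groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\M}{{\mathbf M}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Zbar}{{\overline{\Z}}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
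\newcommand{\cX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\dR}{{\operatorname{dR}}}
\newcommand{\et}{{\operatorname{et}}}
\newcommand{\crys}{{\operatorname{crys}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

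\begin{document}

\begin{abstract}
Consider a curve over a number field, equipped with an abelian scheme and with a non-constant map to a semiabelian variety $G$. We prove that all but finitely many of the points mapping into a given finite rank subgroup of $G$ have adelic Galois image open in the generic one. This extends a finiteness theorem of Cadoret and Tamagawa to division points, whose degrees and heights are both unbounded. We also prove that in an arbitrary smooth projective family over the curve, only finitely many of these points acquire new algebraic cycles. Both results remain true for points that lie in the subgroup only modulo a varying algebraic subgroup of $G$. They are deduced from a local theorem, which confines the exceptions to finitely many residue classes modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

In a family of varieties over a curve, some fibers have more algebraic cycles than the generic fiber, or a smaller Galois image. There are often infinitely many such fibers. We show that only finitely many of them lie above points that belong to a given finite rank subgroup of a semiabelian variety.

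\subsection{Exceptional fibers}

Let $K \subset \Qbar \subset \C$ be a number field. Let $C$ be a smooth geometrically connected curve over $K$, not necessarily complete.

\begin{definition}
Let $A \to C$ be an abelian scheme of relative dimension $g$. Let $\Pi \subset \GL_{2g}(\hat{\Z})$ be the image of $\pi_1^{\et}(C)$ acting on the torsion of $A$. For $x \in C(\Qbar)$ let $\Pi_x \subset \Pi$ be the image of $\Gal(\Qbar/K(x))$. Call $x$ {\em Galois generic} if $\Pi_x$ is open in $\Pi$. For a prime $p$, call $x$ {\em $p$-Galois generic} if the same holds for the images in $\GL_{2g}(\Z_p)$.
\end{definition}

\begin{definition}
Let $Y \to C$ be a smooth projective morphism. Call $x \in C(\Qbar)$ {\em cycle generic} if the Betti class of every algebraic cycle on the geometric fiber $Y_x$ has finite orbit under $\pi_1(C(\C),x)$.
\end{definition}

For a non-isotrivial family of elliptic curves, the points that are not Galois generic are the CM points. For a product of two unrelated families one must add the points where the two fibers become isogenous. In general no such description is known. The basic finiteness result is due to Cadoret and Tamagawa~\cite{CT}: for each $d$, all but finitely many points of degree at most $d$ are generic in both senses. (See Theorem~\ref{T:CT}.)

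\subsection{Groups of finite rank}

Let $\phi\colon C \to G$ be a morphism to a semiabelian variety, defined over $\Qbar$. Let $\Gamma \le G(\Qbar)$ be a subgroup of {\em finite rank}, meaning that $\dim_\Q (\Gamma \otimes \Q) < \infty$.

\begin{definition}
\label{D:CGamma}
Let $C_\Gamma$ be the set of $x \in C(\Qbar)$ such that $\phi(x) \in \Gamma + H(\Qbar)$ for some algebraic subgroup $H \subset G$ for which the composition $C \to G/H$ is non-constant.
\end{definition}

If $\phi$ is non-constant then $C_\Gamma \supset \phi^{-1}(\Gamma)$. The set $C_\Gamma$ can be much larger. For example, if $\phi(t)=(t,1-t) \in \Gm^2$ and $\Gamma$ is the division hull of $2^\Z \times 2^\Z$, then $C_\Gamma$ consists of the solutions of all the equations $t^a(1-t)^b=2^c$ with $a,b,c \in \Z$ and $(a,b) \ne (0,0)$.

The problem we consider is whether all but finitely many points of $C_\Gamma$ are generic. For Galois images this is predicted by the Zilber--Pink conjecture combined with the Mumford--Tate conjecture. For algebraic cycles it is predicted by the extension of the Zilber--Pink conjecture to variations of mixed Hodge structure~\cite{Klingler}. We prove both statements unconditionally, for every family (Theorems \ref{T:galois} and~\ref{T:cycles}).

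The points of a finitely generated group have bounded degree, so \cite{CT} applies to them. For division points neither the degree nor the height is bounded. We make no attempt to control heights. Instead we show that for suitable primes $p$, the exceptional points of $C_\Gamma$ have only finitely many reductions modulo $p$ (Theorem~\ref{T:local}). Two such primes are enough to bound their degrees.

\subsection{Previous work}
\label{S:previous}

For modular and Shimura curves, Buium and Poonen~\cite{BP} proved finiteness theorems for CM points in finite rank subgroups of elliptic curves. Baldi~\cite{Baldi} treated isogeny classes, and Pila and Tsimerman~\cite{PT} obtained independence results for CM points. The analogous problem with two group conditions on a curve was solved for all semiabelian varieties in~\cite{BKS}, after work of many authors. For the locus where two varying elliptic curves become isogenous, Ferrigno~\cite{Ferrigno} proved a finiteness theorem with an additional linear relation in the fibers, under an asymmetry hypothesis that provides a height bound. When $G=\Gm$ and $\Gamma$ is the group of roots of unity, our problem can be approached through the cyclotomic irreducibility theorem of Dvornicich and Zannier~\cite{DZ}.

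Very recently Papas~\cite{Papas} proved the Zilber--Pink conjecture for curves in $Y(1)^3$, and a preprint~\cite{OAI} on that conjecture for mixed Shimura varieties has appeared. We know the latter only through citations and do not use it. Our two main theorems are not cases of the conjecture for mixed Shimura varieties. The first concerns Galois images, and to deduce it from a statement about Mumford--Tate groups one would need the Mumford--Tate conjecture. The second concerns arbitrary families, whose period domains need not be Hermitian.

Several of the ideas that we use come from earlier work. Comparing a $p$-adic point with its Frobenius conjugates, and treating ramified points separately, goes back to the work of Raynaud~\cite{Raynaud}, Coleman~\cite{Coleman} and Buium~\cite{Buium} on torsion points. In~\cite{BP} an equation coming from an elliptic curve is played against one coming from a modular curve. Theorem~\ref{T:local} is a qualitative extension of the resulting local finiteness for canonical lifts to arbitrary families, with no assumption of ordinarity or on ramification. Dogra~\cite{Dogra}, Dogra and Pandit~\cite{DP}, and Dogra and Saha~\cite{DS} have developed the Buium--Coleman method for unlikely intersections in algebraic groups. In particular, \cite{DP} bounds the reduction modulo $p$ of the Zilber--Pink locus of a curve in an abelian variety. Our crystalline description of exceptional fibers is the one used by Maulik and Poonen~\cite{MP}. Lemma~\ref{L:Ax} is an Ax--Schanuel inequality of the type proved in~\cite{BCFN}; we include a proof, by the method of~\cite{Ax}. Extracting uniform statements from such inequalities by compactness is an idea of Zilber~\cite{Zilber}. The argument with inertia in Lemma~\ref{L:conjugates} is adapted from Boxall~\cite{Boxall}.

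\subsection{Structure of the paper}

Sections \ref{S:global} and~\ref{S:local} contain the global and the local statements. The geometric input, a finiteness theorem for formal arcs, is proved in Section~\ref{S:arcs}. Section~\ref{S:local proof} deduces the $p$-adic theorem from it, and Section~\ref{S:global proof} passes from there to number fields.

\section{Statement of the global results}
\label{S:global}

In this section $C$, $\phi$, $G$ and $\Gamma$ are as in Definition~\ref{D:CGamma}.

\subsection{Finiteness for Galois images}

\begin{theorem}[Open image at division points]
\label{T:galois}
Let $A \to C$ be an abelian scheme. Then all but finitely many points of $C_\Gamma$ are Galois generic.
\end{theorem}

\begin{corollary}
\label{C:GSp}
Suppose that $A \to C$ is principally polarized and that its monodromy group is Zariski dense in $\Symp_{2g}$. Then $\Pi_x$ is open in $\GSp_{2g}(\hat{\Z})$ for all but finitely many $x \in C_\Gamma$.
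\end{corollary}

\begin{proof}
By strong approximation~\cite{Nori}, the closure of the monodromy group is open in $\Symp_{2g}(\hat{\Z})$. The multiplier is the cyclotomic character, so $\Pi$ is open in $\GSp_{2g}(\hat{\Z})$.
\end{proof}

For instance, by \cite[Theorem~10.1.16]{KS} the corollary applies to the Jacobians of the curves $y^2=(z^{2g}-5)(z-t)$. So their adelic Galois image is open in $\GSp_{2g}(\hat{\Z})$ for all but finitely many $t$ of the form $\zeta 2^a 3^b$, with $\zeta$ a root of unity and $a,b \in \Q$.

\begin{remark}
Galois generic points are Hodge generic, by~\cite{DeligneAH}. Thus Theorem~\ref{T:galois} contains the part of the Zilber--Pink conjecture for curves in ${\mathcal A}_g \times G$ that imposes one condition on each factor. In view of~\cite{OAI}, we claim no priority for this consequence.
\end{remark}

\subsection{Finiteness for algebraic cycles}

\begin{theorem}[No new cycles at division points]
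\label{T:cycles}
Let $Y \to C$ be a smooth projective morphism. Then all but finitely many points of $C_\Gamma$ are cycle generic.
\end{theorem}

\begin{corollary}
For all but finitely many $x \in C_\Gamma$, the Picard number of $Y_x$ equals that of the geometric generic fiber.
\end{corollary}

\begin{proof}
Let $x$ be cycle generic. After a finite \'etale base change, the divisor classes on $Y_x$ are monodromy invariant. By \cite[4.1.1]{HodgeII} and the semisimplicity of polarizable Hodge structures, they are restrictions of rational Hodge classes on a smooth projective compactification of $Y$. Now apply the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

For example, in a Lefschetz pencil over $\Qbar$ of surfaces of degree at least $4$ in ${\mathbf P}^3$, all but finitely many members with parameter in a given finite rank subgroup of $\Qbar^\times$ have Picard number~$1$.

Theorems \ref{T:galois} and~\ref{T:cycles} will be proved in Section~\ref{S:global proof}. The proofs are not effective. Also, Theorem~\ref{T:cycles} says nothing about Hodge classes that are not known to be algebraic.

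\section{Statement of the local results}
\label{S:local}

\subsection{Conventions and notation}
\label{S:conventions}

Fix a smooth projective morphism $f\colon Y \to C$ and a morphism $\phi\colon C \to G$, both over $K$, and an integer $i \ge 0$. The local system $\VV:=R^{2i}f_*\Q(i)$ on $C(\C)$ is a polarizable variation of Hodge structure of weight $0$ with an integral lattice. Let $\M$ be the Zariski closure of its monodromy group. Let $\cV:=H^{2i}_{\dR}(Y/C)(i)$, with its Gauss--Manin connection $\nabla$ and its Hodge filtration $F^\bullet$, indexed so that cycle classes lie in $F^0$.

Let $\cV^+$ be the largest $\nabla$-stable subbundle of $F^0\cV$. It is the stable term of the sequence
\[
 \cV_0:=F^0\cV, \qquad \cV_{k+1}:=\ker\left(\cV_k \stackrel{\nabla}{\longrightarrow} (\cV/\cV_k) \otimes \Omega^1_C\right),
\]
so its formation commutes with extension of $K$.

Until the end of Section~\ref{S:degrees} we assume the following.
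\begin{enumerate}
\item[(H1)] The curve $C$ is the complement of a nonempty finite set of $K$-points, called {\em cusps}, in a smooth projective curve. The bundle $\cV$ is free, and $\M$ is connected.
\item[(H2)] The group $G$ is an abelian variety or a split torus, of dimension $n \ge 1$, and $\phi(C)$ lies in no translate of a proper algebraic subgroup.
\end{enumerate}
One can always achieve (H1) by enlarging $K$, shrinking $C$, and passing to a finite \'etale cover. Let $\omega=(\omega_1,\ldots,\omega_n)$ be the pullback to $C$ of a basis of invariant $1$-forms on $G$. By (H2) the $\omega_k$ are linearly independent. They have at most simple poles at the cusps.

\subsection{Finiteness modulo $p$}

\begin{definition}
A place $v$ of $K$ is {\em good} if $K_v=\Q_p$ with $p \ge 3$ and the following hold.
\begin{enumerate}
\item $C_{\Q_p}$ is the generic fiber of the complement $\cC$ of finitely many disjoint sections in a smooth projective curve $\cX$ over $\Z_p$.
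\item $Y$ extends to a smooth projective $\cC$-scheme.
\item $G$ extends to an abelian scheme or split torus $\cG$ over $\Z_p$, and $\phi$ extends to $\cC \to \cG$. In the abelian case $\phi$ extends to $\cX$.
\item The $\omega_k$ come from a $\Z_p$-basis of invariant forms on $\cG$, and their reductions $\bar{\omega}_k$ are linearly independent.
\end{enumerate}
\end{definition}

All but finitely many places of degree $1$ are good. Fix one. A bar over a point or a form will denote its reduction.

\begin{definition}
Let $x \in \cC(\Zbar_p)$.
\begin{enumerate}
\item A {\em Tate vector} at $x$ is the image in $\cV_x$, under the de Rham comparison isomorphism, of a class in $H^{2i}_{\et}(Y_x,\Q_p(i))$ fixed by an open subgroup of $\Gal(\Qbar_p/\Q_p(x))$. Call $x$ a {\em Tate point} if some Tate vector at $x$ lies outside $\cV^+_x$.
\item Call $x$ a {\em division point} if there is a connected algebraic subgroup $H \subsetneq G_{\Q_p}$ such that the image of $x$ in $G/H$ has a positive multiple in $(G/H)(\Q_p)$.
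\end{enumerate}
\end{definition}

\begin{theorem}[Finiteness modulo $p$]
\label{T:local}
At a good place, the points that are both Tate points and division points have finite image in $\cC(\Fbar_p)$.
\end{theorem}

Neither condition suffices alone. Every residue class contains a division point if $G=\Gm$ and $\phi$ is an open immersion. For the square of the Legendre family and $i=1$, every ordinary residue class contains a Tate point, namely the canonical lift. Theorem~\ref{T:local} will be proved in Section~\ref{S:local proof}.

\subsection{Finiteness for formal arcs}

An {\em arc} is a point of $C(\C[[s]])$ that does not lie in $C(\C)$. For an arc $x$, the module $x^*\cV$ has a horizontal basis, unique up to a constant matrix. We write $b \cdot \Lambda$ for $\sum b_k\Lambda_k$.

\begin{definition}
\label{D:tied}
Let $E \subset \C[[s]]$ be a $\C$-subspace. An arc $x$ is {\em tied to $E$} if
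\begin{enumerate}
\item[(a)] some element of $x^*F^0\cV \setminus x^*\cV^+$ has all its coordinates in $E$, with respect to a horizontal basis of $x^*\cV$; and
\item[(b)] there exist $\Lambda \in \C[[s]]^n$ and $b \in E^n \setminus \{0\}$ such that $d\Lambda=x^*\omega$ and $b \cdot \Lambda \in E$.
\end{enumerate}
\end{definition}

\begin{theorem}[Uniform finiteness for arcs]
\label{T:arcs}
For each $D$ there exists $N(D)$ such that if $\dim E \le D$, then at most $N(D)$ arcs are tied to $E$.
\end{theorem}

Theorem~\ref{T:arcs} will be proved in Section~\ref{S:arcs}.

\subsection{Strategy of the proofs}

Let $x$ be both a Tate point and a division point, and let $x_0=x,x_1,\ldots,x_r$ be suitable conjugates of $x$ over $\Q_p$. Parallel transport and Frobenius carry the Tate vector $w$ at $x_0$ to its conjugate at $x_j$, which lies in $F^0$. This gives one equation for each $j$. A linear form $b$ vanishing on $\Lie H$ takes the same value on all the logarithms $\log \phi(x_j)$. This gives a second equation for each $j$. So each conjugate adds one unknown and at least two equations, while $w$ and $b$ contribute a bounded number of unknowns.

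We choose the conjugates so that the equations become rigid analytic on a single affinoid, independent of $x$. If $x$ ranges over infinitely many residue classes, then the system has infinitely many solutions, and hence a formal arc of solutions. Its components are $r+1$ arcs tied to a space whose dimension is bounded independently of $r$. For large $r$ this contradicts Theorem~\ref{T:arcs}.

For the global results, observe that the conjugates over $K$ of a point of $C_\Gamma$ differ in $G/H$ by torsion points. A torsion point is determined by its reductions at two places of different residue characteristics. Theorem~\ref{T:local} at two such places therefore bounds the number of conjugates.

\section{Proof of the result on arcs}
\label{S:arcs}

In this section we work over $\C$.

\subsection{Review of monodromy}
\label{S:monodromy}

We use the following facts about a polarizable integral variation of Hodge structure on a smooth connected complex variety.
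\begin{enumerate}
\item[(M1)] The identity component of the Zariski closure of the monodromy group is semisimple \cite[4.2.9]{HodgeII}. It is a normal subgroup of the generic Mumford--Tate group \cite[Theorem~1]{Andre}.
\item[(M2)] The complexified variation is a direct sum $\bigoplus S_j \otimes T_j$, where the $S_j$ are complex variations on pairwise non-isomorphic irreducible local systems, and the $T_j$ are constant complex Hodge structures \cite[1.13]{DeligneFin}.
\end{enumerate}

Fix $o \in C(\C)$, let $V:=\VV_o \otimes \C$, and let $\fm:=\Lie \M$. The connection $\nabla$ has regular singularities, so every sub-local system of a tensor construction on $\VV_\C$ comes from an algebraic subbundle~\cite{DeligneED}. Hence the isomorphisms $V \to \cV_x$ obtained by composing an element of $\M(\C)$ with a parallel transport form an algebraic principal $\M$-bundle $\cP \to C$. If $P$ denotes the tautological isomorphism, then $\theta:=P^{-1}\nabla P$ is an algebraic $1$-form on $\cP$ with values in $\fm_\C$, and $d\theta+\frac12[\theta,\theta]=0$. Every arc lifts to a horizontal arc in $\cP$.

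\begin{lemma}
\label{L:plus}
Let $\cF$ be a field containing $\C$. Let $P \in \cP(\cF)$ lie above $x \in C(\cF)$, and let $w \in V \otimes \cF$. If $Pgw \in F^0\cV_x$ for all $g \in \M(\C)$, then $Pw \in \cV^+_x$.
\end{lemma}

\begin{proof}
The assertion is an inclusion between two Zariski closed subsets of $\cP \times V$, so we may assume that $\cF=\C$. In the notation of (M2), the vectors $Pgw$ span a subspace of the form $\bigoplus S_{j,x} \otimes T'_j$ with $T'_j \subset T_j$. Let $a_j$ be the largest integer such that $F^{a_j}S_j=S_j$. Then $S_{j,x} \otimes T'_j \subset F^0$ if and only if $T'_j \subset F^{-a_j}T_j$. This condition does not involve $x$. So $\bigoplus S_j \otimes T'_j$ defines a $\nabla$-stable subbundle of $F^0\cV$, which must lie in $\cV^+$.
\end{proof}

\subsection{Special correspondences}

Call an irreducible curve $Z \subset C \times C$ {\em special} if it dominates both factors and the monodromy group of $\operatorname{pr}_1^*\VV \oplus \operatorname{pr}_2^*\VV$ on its normalization is not Zariski dense in $\M \times \M$.

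\begin{lemma}
\label{L:countable}
There are only countably many special curves.
\end{lemma}

\begin{proof}
Let $\tilde{C}$ be the universal cover of $C(\C)$, and trivialize $\VV$ on it. Let $Z$ be special, and let $\tilde{Z}$ be an irreducible component of its preimage in $\tilde{C}^2$. The Zariski closure of the monodromy group of $Z$, computed on $\tilde{Z}$, has as Lie algebra a proper $\Q$-subalgebra $\fm_Z \subset \fm \oplus \fm$ that surjects onto both factors. Since $\fm$ is semisimple, $\fm_Z$ is not an ideal.

The set of points of $\tilde{C}^2$ at which $\fm_Z$ is a sub-Hodge structure of $\End(\VV_o \oplus \VV_o)$ is closed analytic: it is the set where the top exterior power of $\fm_Z$ lies in $F^0$. By (M1) on the normalization of $Z$, this set contains $\tilde{Z}$. By (M1) on $C^2$, it contains no Hodge generic point, since otherwise $\M \times \M$ would normalize $\fm_Z$. So $\tilde{Z}$ is one of its countably many irreducible components. Finally, $\fm \oplus \fm$ has only countably many $\Q$-subspaces.
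\end{proof}

\subsection{A transcendence inequality}

Let $(\cF,\partial)$ be a differential field with field of constants $\C$. A {\em horizontal triple} $(x,P,\Lambda)$ consists of a point $x \in C(\cF) \setminus C(\C)$, a point $P \in \cP(\cF)$ above $x$, and a vector $\Lambda \in \cF^n$, such that contraction with $\partial$ annihilates $P^*\theta$ and $d\Lambda-x^*\omega$. Here all forms are taken in $\Omega^1_{\cF/\C}$.

\begin{lemma}
\label{L:Ax}
Let $(x_j,P_j,\Lambda_j)$, for $1 \le j \le r$, be horizontal triples such that no pair $(x_j,x_k)$ with $j \ne k$ lies on a special curve. Let $\cL \subset \cF$ be the field that they generate over $\C$. Let $U \subset (\C^n)^r$ be the smallest subspace such that $\eta:=(x_j^*\omega)_j$ lies in $U \otimes \Omega^1_{\cF/\C}$. Then
\begin{enumerate}
\item $\Lambda:=(\Lambda_j)_j$ lies in $\Lambda^0+U \otimes \cF$ for some $\Lambda^0 \in (\C^n)^r$;
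\item $\trdeg_\C \cL \ge r\dim \M+\dim U$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a linear form $\lambda$ vanishes on $U$, then $\partial(\lambda(\Lambda))=0$, so $\lambda(\Lambda) \in \C$. This proves~(1).

Regard $U$ as an abelian Lie algebra. By (1), the form $\Theta:=((P_j^*\theta)_j,\,d\Lambda-\eta)$ has values in $\fm_\C^r \oplus U$. It satisfies
\begin{equation}
\label{E:MC}
 d\Theta+\tfrac12[\Theta,\Theta]=0, \qquad \iota_\partial\Theta=0,
\end{equation}
so it is killed by the Lie derivative $L_\partial=d\iota_\partial+\iota_\partial d$. Let $\fa \subset \fm_\C^r \oplus U$ be the smallest subspace in which $\Theta$ has its values. Write $\Theta=\sum e_k \otimes \alpha_k$, where $(e_k)$ is a basis of $\fa$. The forms $\alpha_k \in \Omega^1_{\cL/\C}$ are linearly independent over $\C$. They are also linearly independent over $\cF$: applying $L_\partial$ to a shortest relation, normalized to have a coefficient $1$, shows that its coefficients are constants. Hence $\trdeg_\C \cL \ge \dim \fa$, and it remains to show that $\fa=\fm_\C^r \oplus U$.

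The products $\alpha_k \wedge \alpha_l$ with $k<l$ are linearly independent. Reducing the first equation of \eqref{E:MC} modulo $\fa$ therefore shows that $\fa$ is a Lie subalgebra. Let $\fa_1$ be its image in $\fm_\C^r$.

Let $Z$ be a smooth variety with function field $\cL$ on which all the $P_j$ are morphisms. For $j \ne k$, the image of $(x_j,x_k)\colon Z \to C^2$ is dense either in $C^2$ or in a curve that dominates both factors and is not special. A dominant morphism of smooth varieties induces a map on fundamental groups whose image has finite index. So the Lie algebra of the Zariski closure of the monodromy group of $\bigoplus x_j^*\VV$ on $Z$ surjects onto each factor, and each pair of factors, of $\fm^r$. Taking iterated brackets and using $\fm=[\fm,\fm]$, we see that it contains each factor. Thus this monodromy group is Zariski dense in $\M^r$.

On the other hand, the $P_j$ identify $\bigoplus x_j^*\cV$ with a trivial bundle whose connection form has values in $\fa_1$. So the monodromy group lies in the connected Lie subgroup with Lie algebra $\fa_1$, and in particular normalizes $\fa_1$. Hence $\fa_1$ is an ideal of the semisimple algebra $\fm_\C^r$. The Lie subgroup is then algebraic, and so $\fa_1=\fm_\C^r$.

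It follows that $\fa \supset [\fa,\fa]=\fm_\C^r$, so $\fa=\fm_\C^r \oplus U'$ with $U' \subset U$. Let $\lambda$ be a linear form on $(\C^n)^r$ vanishing on $U'$. Then $\lambda(\eta)=d(\lambda(\Lambda))$. On a smooth projective model of $\cL$ the form $\lambda(\eta)$ has at most simple poles, while the differential of a non-constant function has a pole of order at least $2$. So $\lambda(\eta)=0$, and $\lambda$ vanishes on $U$. Thus $U'=U$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:arcs}}

Suppose that for every $k$ there is a space $E_k$ of dimension at most $D$ with $k$ distinct arcs tied to it. Let $(\cF,\partial)$ be the ultrapower of $(\C((s)),d/ds)$ with respect to a non-principal ultrafilter on the set of indices $k$. Its field of constants is the corresponding ultrapower of $\C$, an algebraically closed field of the same cardinality as $\C$. All the algebraic data $C,\cV,F^0,\cV^+,\M,\cP,\theta,\omega$ are defined over a countable subfield of $\C$. We identify the constants of $\cF$ with $\C$ by an isomorphism that fixes this subfield.

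The ultraproduct $E \subset \cF$ of the $E_k$ is a $\C$-space of dimension at most $D$. So the field $\cE:=\C(E)$ has transcendence degree at most $D$. An ultraproduct of finite sets whose sizes tend to infinity is uncountable. Hence there are uncountably many $x \in C(\cF)$ for which there exist a horizontal triple $(x,P,\Lambda)$ and vectors $w \in V \otimes \cE$ and $b \in \cE^n \setminus \{0\}$ satisfying
\begin{equation}
\label{E:tied}
 Pw \in F^0\cV_x \setminus \cV^+_x, \qquad b \cdot \Lambda \in \cE.
\end{equation}
By Lemma~\ref{L:countable}, for each such $x$ there are only countably many $x'$ with $(x,x')$ on a special curve. So we can choose $r:=D+1$ solutions $(x_j,P_j,\Lambda_j,w_j,b_j)$ of \eqref{E:tied} to which Lemma~\ref{L:Ax} applies. We use the notation of that lemma, and bound $\trdeg_\C\cL$ from above.

Let $(x_j)_{j \in J}$ be a maximal subfamily that is algebraically independent over $\C$. Then
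\[
 \trdeg_\cE \cE(x_1,\ldots,x_r) \le \#J.
\]
The forms $x_j^*\omega_k$ with $j \in J$ and $1 \le k \le n$ are linearly independent over $\C$, so $U$ surjects onto $(\C^n)^J$. The linear forms $u \mapsto b_j \cdot u_j$, for $j \in J$, are therefore independent on $U \otimes \cE$. By \eqref{E:tied} and Lemma~\ref{L:Ax}(1),
\[
 \trdeg_\cE \cE(\Lambda) \le \dim U-\#J.
\]
Finally, by \eqref{E:tied} and Lemma~\ref{L:plus}, the condition $Pw_j \in F^0\cV_{x_j}$ defines a proper closed subset of the geometrically irreducible variety $\cP_{x_j}$. This subset is defined over $\cE(x_j)$ and contains $P_j$. So
\[
 \trdeg_{\cE(x_j)} \cE(x_j,P_j) \le \dim \M-1.
\]
Adding these inequalities gives
\[
 \trdeg_\C \cL \le D+\dim U+r(\dim \M-1) < r\dim \M+\dim U,
\]
which contradicts Lemma~\ref{L:Ax}(2). \qed

\section{Proof of the local finiteness theorem}
\label{S:local proof}

Fix a good place, of residue characteristic $p$. Let $\Fr$ denote the $p$-power Frobenius. Say that $\sigma \in \Gal(\Qbar_p/\Q_p)$ has {\em degree $a$} if it induces $\Fr^a$ on $\Fbar_p$.

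\subsection{Review of crystalline cohomology}

Let $\cU$ be the affinoid over $\Q_p$ attached to $\cC$, so that $\cU(\Qbar_p)=\cC(\Zbar_p)$. Choose generators $t_1,\ldots,t_m$ of the $\Z_p$-algebra $\cO(\cC)$. For $a \ge 0$ and $\rho \in p^\Q$ with $\rho<1$, define the affinoid
\[
 T_a(\rho):=\{\,(x,x') \in \cU \times \cU : |t_k(x')-t_k(x)^{p^a}| \le \rho \text{ for all } k\,\}.
\]
It lies in the tube of the graph of $\Fr^a$. We need two facts.
\begin{enumerate}
\item[(C1)] Let $L/\Q_p$ be a finite extension with residue field $k_L$, let $x \in \cC(\cO_L)$, and put $H_{\bar{x}}:=H^{2i}_{\crys}(Y_{\bar{x}}/W(k_L))[1/p]$. There is a functorial isomorphism $\cV_x \simeq H_{\bar{x}} \otimes L$ \cite{BO}. The de Rham image of a $\Gal(\Qbar_p/L)$-invariant class in $H^{2i}_{\et}(Y_x,\Q_p(i))$ lies in $F^0\cV_x \cap H_{\bar{x}}$, and the crystalline Frobenius $\varphi$ multiplies it by $p^i$ \cite{FaltingsCrys,Tsuji}.
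\item[(C2)] The restriction of $(\cV,\nabla)$ to $\cU$ is the realization of a convergent $F$-isocrystal on $\cC_{\F_p}$. Its fiber at $\bar{x}$ is $(H_{\bar{x}},\varphi)$, compatibly with (C1) \cite[\S3]{Ogus}.
\end{enumerate}

On the tube of the graph of $\Fr^a$, the isocrystal in (C2) is realized by $\operatorname{pr}_1^*\cV$, and its pullback by $\Fr^a$ is realized by $\operatorname{pr}_2^*\cV$. Multiply the $a$-th iterate of the Frobenius structure by $p^{-ai}$ and take the inverse. This gives a horizontal rigid analytic isomorphism
\[
 \epsilon_a\colon \operatorname{pr}_1^*\cV \longrightarrow \operatorname{pr}_2^*\cV \qquad \text{on } T_a(\rho).
\]
Let $w$ be a Tate vector at $x$, and let $\sigma$ have degree $a$, with $(x,\sigma x) \in T_a(\rho)$. Then $\sigma w$ is the base change of $w \in H_{\bar{x}}$ by $\Fr^a$, and $\varphi^a w=p^{ai}w$. Therefore
\begin{equation}
\label{E:transport}
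 \epsilon_a(x,\sigma x)\,w=\sigma w \in F^0\cV_{\sigma x}.
\end{equation}

\subsection{Conjugates of division points}
\label{S:conjugates}

Let $H \subsetneq G_{\Q_p}$ be a connected subgroup and let $G':=G/H$. The quotient map extends to a smooth surjection $\cG \to \cG'$ of abelian schemes or tori over $\Z_p$. For tori this is clear. For abelian varieties it is a theorem of Raynaud \cite[\S7.5, Theorem~4]{BLR}, which applies because $1<p-1$. Let $\psi\colon \cC \to \cG'$ be the composition with $\phi$. By smoothness and the definition of a good place,
\begin{equation}
\label{E:forms}
 \text{\parbox{0.8\textwidth}{a nonzero invariant form on $\cG'_{\F_p}$ pulls back under $\psi$ to a nonzero element of $\F_p\bar{\omega}_1+\cdots+\F_p\bar{\omega}_n$.}}
\end{equation}
The last set is finite and independent of $H$. Let $\Xi_0 \subset \cC(\Fbar_p)$ be the finite set of zeros of its nonzero elements.

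If $\bar{x} \notin \Xi_0$, then $\psi$ is unramified at $\bar{x}$. So for every $x'$ with $\bar{x}'=\bar{x}$ and every proper ideal ${\mathfrak b} \subset \Zbar_p$,
\begin{equation}
\label{E:unramified}
 \psi(x') \equiv \psi(x) \pmod{{\mathfrak b}} \quad \Longrightarrow \quad x' \equiv x \pmod{{\mathfrak b}}.
\end{equation}

\begin{lemma}
\label{L:conjugates}
For each $r \ge 1$ there exists $\rho \in p^\Q$ with $\rho<1$ having the following property. Let $x$ be a division point such that $\bar{x} \notin \Xi_0$ and $[\F_p(\bar{x}):\F_p]>r$. Then there exist $\sigma_0=1,\sigma_1,\ldots,\sigma_r \in \Gal(\Qbar_p/\Q_p)$, of degrees $a_0,\ldots,a_r$, such that the points $\sigma_jx$ are distinct, $(x,\sigma_jx) \in T_{a_j}(\rho)$ for all $j$, and
\begin{enumerate}
\item[(I)] either $a_j=0$ for all $j$,
\item[(II)] or $a_j=j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e:=p^{4n^2+2nr}$ and $\rho:=p^{-1/e^2}$. Choose $H$ as in the definition of a division point, and let $y:=\psi(x)$. Let $I$ be the inertia group and let $I' \subset I$ be the subgroup acting trivially on $G'[p]$. Then $[I:I'] \le p^{4n^2}$. For $\tau \in I'$, the point $\xi_\tau:=\tau y-y$ is torsion and reduces to $0$, so its order is a power of $p$.

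Suppose first that some $\xi_\tau$ has order at least $p^r$. We have $\xi_{\tau^p}=(1+\tau+\cdots+\tau^{p-1})\xi_\tau$. On the $p$-adic Tate module of $G'$ we have $\tau \equiv 1 \pmod{p}$. Since $p$ is odd, it follows that $1+\tau+\cdots+\tau^{p-1} \equiv p \pmod{p^2}$, so this operator is $p$ times an automorphism. Thus replacing $\tau$ by $\tau^p$ divides the order of a nonzero $\xi_\tau$ by exactly $p$. So for $1 \le j \le r$ there is a power $\sigma_j$ of $\tau$ such that $\xi_{\sigma_j}$ has order $p^j$. The points $\sigma_jy$ are distinct, and hence so are the $\sigma_jx$. Each $\xi_{\sigma_j}$ reduces to $0$ and is defined over a field of degree at most $p^{2nr}$ over $\Q_p$. It is therefore zero modulo ${\mathfrak b}:=\{z : |z| \le \rho\}$. By \eqref{E:unramified} we have $(x,\sigma_jx) \in T_0(\rho)$. This is case~(I).

Otherwise every $\xi_\tau$ lies in $G'[p^r]$, so the $I$-orbit of $y$ has at most $e$ elements. By \eqref{E:unramified} with ${\mathfrak b}=0$, the same holds for $x$. Choose $\sigma$ of degree $1$ and let $\sigma_j:=\sigma^j$. The points $\sigma_jx$ have distinct reductions. The field $\Q_p(x,\sigma_jx)$ has ramification index at most $e^2$, and the elements $t_k(\sigma_jx)-t_k(x)^{p^j}$ lie in its maximal ideal. So $(x,\sigma_jx) \in T_j(\rho)$. This is case~(II).
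\end{proof}

\subsection{Proof of Theorem~\ref{T:local}}

Let $D:=\rank \cV+3n+1$. Choose $r \ge \max(N(D),2n+1)$, and take $\rho$ from Lemma~\ref{L:conjugates}. Suppose that the theorem is false. Then there is an infinite set $\Sigma$ of points with distinct reductions, each of them both a Tate point and a division point, all of which satisfy the same case of Lemma~\ref{L:conjugates}. Let $a_0,\ldots,a_r$ be the corresponding degrees.

\medskip
{\em Step 1: the equations.} Let $\cT$ be the affinoid of tuples $(x_0,\ldots,x_r,b,w)$ in which $(x_0,x_j) \in T_{a_j}(\rho)$ for all $j$, the vector $b$ lies in the closed unit polydisc of dimension $n$, and $w \in \cV_{x_0}$ has integral coordinates in a fixed basis of $\cV$.

Define a monic polynomial $Q(T)=\sum_{k=0}^q c_kT^k \in \Z[T]$ as follows. In case~(I) let $Q:=T-1$. In case~(II) let $Q:=(T-1)\chi(T)$, where $\chi$ is the characteristic polynomial of Frobenius on $\cG_{\F_p}$ if $G$ is abelian, and $\chi:=T-p$ if $G$ is a torus. In both cases $Q(1)=0$ and $q \le 2n+1$. At every point of $\cT$, and for $0 \le j \le r-q$, the point $\sum_k c_k\phi(x_{j+k})$ reduces to $0$.

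Let $\log\colon \cG(\Zbar_p) \to \Lie G \otimes \Qbar_p=\Qbar_p^{\,n}$ be the $p$-adic logarithm, written in the coordinates given by our basis of invariant forms. It is a homomorphism, and it is rigid analytic on the kernel of reduction. So
\[
 \ell_j:=\log\Bigl(\sum_k c_k\phi(x_{j+k})\Bigr) \qquad (0 \le j \le r-q)
\]
is a vector of rigid analytic functions on $\cT$, and
\begin{equation}
\label{E:dlog}
 d\ell_j=\sum_k c_k\,x_{j+k}^*\omega.
\end{equation}
Consider the following system of analytic equations on $\cT$:
\begin{align}
\label{E:system1}
 w_j:=\epsilon_{a_j}(x_0,x_j)\,w &\in F^0\cV_{x_j} && (0 \le j \le r),\\
\label{E:system2}
 b \cdot \ell_j &=0 && (0 \le j \le r-q).
\end{align}

Each $x \in \Sigma$ gives a solution. Take $x_j:=\sigma_jx$. Take for $w$ a Tate vector outside $\cV^+_x$, multiplied by a power of $p$ to make it integral. Take for $b$ a nonzero vector in $\Z_p^n$ that annihilates $\Lie H$. Then \eqref{E:system1} follows from \eqref{E:transport}. A positive multiple of $\phi(x_j)-\phi(x_0)$ lies in $H$, so $b \cdot \log\phi(x_j)$ is independent of $j$. Since $Q(1)=0$, this gives \eqref{E:system2}.

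Let $\cS \subset \cT(\Qbar_p)$ consist of one such solution for each $x \in \Sigma$. At every point of $\cS$ the $x_j$ are distinct, $b \ne 0$, and $w_j=\sigma_jw \notin \cV^+_{x_j}$.

\medskip
{\em Step 2: an arc of solutions.} The ring $\cO(\cT)$ is noetherian. So the Zariski closure of $\cS$ in $\Spec \cO(\cT)$ has an irreducible component $\Spec R$, with $R$ a domain, in which the points of $\cS$ are dense and infinite in number. Equations \eqref{E:system1} and~\eqref{E:system2} hold over $R$.

Affinoid algebras are excellent, so the regular locus of $\Spec R$ is a nonempty open set. Let $z \in \cS$ lie in it, and let $L \subset \Qbar_p$ be its residue field. Then $R$ embeds in its completion $L[[s_1,\ldots,s_d]]$ at $z$. Fix a non-constant function $t \in \cO(C)$. For each $j$, the map $x_j$ is injective on $\cS$, because the points of $\Sigma$ have distinct reductions. So $t(x_j) \in R$ takes infinitely many values, and its image in $L[[s_1,\ldots,s_d]]$ does not lie in $L$. For general $u_1,\ldots,u_d \in L$, the substitution $s_k \mapsto u_ks$ leaves all the $t(x_j)$ non-constant.

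We obtain an $L[[s]]$-point of $\cT$, centered at $z$, that satisfies \eqref{E:system1} and~\eqref{E:system2}. Choose a $K$-isomorphism $\Qbar_p \simeq \C$. Then $x_0,\ldots,x_r$ become arcs. Evaluating at $s=0$ shows that they are distinct, that $b \ne 0$, and that $w_j \notin x_j^*\cV^+$.

\medskip
{\em Step 3: the space $E$.} Since $\epsilon_{a_j}$ is horizontal, it takes a horizontal basis of $x_0^*\cV$ to one of $x_j^*\cV$. In these bases $w$ and $w_j$ have the same coordinates.

For $0 \le j<q$ choose any $\Lambda_j \in \C[[s]]^n$ with $d\Lambda_j=x_j^*\omega$. Define $\Lambda_q,\ldots,\Lambda_r$ recursively by $\sum_k c_k\Lambda_{j+k}=\ell_j$. By \eqref{E:dlog} we have $d\Lambda_j=x_j^*\omega$ for all $j$. By \eqref{E:system2},
\[
 \sum_k c_k\,(b \cdot \Lambda_{j+k})=0 \qquad (0 \le j \le r-q),
\]
so the series $b \cdot \Lambda_j$ span a $\C$-space of dimension at most $q$.

Let $E$ be spanned by these series, the entries of $b$, and the coordinates of $w$ in a horizontal basis. Then $\dim E \le q+n+\rank \cV \le D$. The $r+1$ distinct arcs $x_0,\ldots,x_r$ are all tied to $E$. This contradicts Theorem~\ref{T:arcs}. \qed

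\section{Proofs of the global results}
\label{S:global proof}

We use the following known results.

\begin{theorem}
\label{T:CT}
\hfill
\begin{enumerate}
\item {\rm (Cadoret--Tamagawa~\cite{CT})} Let $f\colon Y \to C$ be smooth and projective, and consider the representation of $\pi_1^{\et}(C)$ given by a Tate twist of some $R^jf_*\Q_p$. For each $d$ there are only finitely many $x \in C(\Qbar)$ with $[K(x):K] \le d$ such that the image of $\Gal(\Qbar/K(x))$ is not open in the image of $\pi_1^{\et}(C)$.
\item {\rm (Hui~\cite{Hui}, Cadoret~\cite{Cadoret})} For an abelian scheme over $C$, a point that is $p$-Galois generic for one prime $p$ is Galois generic.
\end{enumerate}
\end{theorem}

\subsection{Bounding degrees}
\label{S:degrees}

We keep the notation and hypotheses of Section~\ref{S:conventions}. Let $v$ be a good place and let $x \in C(\Qbar)$. Say that $x$ is a {\em Tate point at $v$} if, for every $K$-embedding $\iota\colon \Qbar \to \overline{K}_v$, the point $\iota x$ either reduces to a cusp or is a Tate point.

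Let $S$ be a set of finite places of $K$. Say that $x$ is an {\em $S$-division point} if there is a connected $K$-subgroup $H \subsetneq G$ such that the image of $x$ in $G/H$ has a positive multiple in $(G/H)(K)$. When $G$ is a torus we require in addition that $G/H \simeq \Gm$ and that this multiple be a unit at every finite place outside $S$.

\begin{lemma}
\label{L:degree}
Let $v,v' \notin S$ be good places of distinct residue characteristics $p,p'$. Then the $S$-division points that are Tate points at both $v$ and $v'$ have bounded degree over $K$.
\end{lemma}

\begin{proof}
Extend $v$ and $v'$ to $\Qbar$. Let $\Xi \subset \cX(\Fbar_p)$ be the union of the finite set given by Theorem~\ref{T:local} at $v$ and the reductions of the cusps. Define $\Xi'$ in the same way at $v'$. Let $x$ be a point as in the statement, with subgroup $H$, and let $\psi\colon C \to G/H$ be the composition. Every conjugate of $x$ over $K$ reduces into $\Xi$ at $v$ and into $\Xi'$ at $v'$.

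Let $x'$ be such a conjugate. We claim that $\psi$ extends to a morphism from a neighborhood of $\bar{x}'$ in $\cX$ to the model $\cG'$ of $G/H$. This needs proof only if $G$ is a torus and $\bar{x}'$ is the reduction of a cusp. Since $\psi$ is a unit on $\cC$, near $\bar{x}'$ it is a unit times $t^a$, where $t$ is a local equation of the cuspidal section. Now $|\psi(x')|_v=1$ and $0<|t(x')|_v<1$, so $a=0$. This proves the claim, and the same argument applies at $v'$.

Suppose that two conjugates $x',x''$ have the same reduction at $v$ and also at $v'$. The point $\psi(x')-\psi(x'')$ is torsion. By the claim it reduces to $0$ at both places, so its order is a power of $p$ and a power of $p'$. Hence $\psi(x')=\psi(x'')$.

It remains to bound the fibers of $\psi$ on the $v$-adic residue disc of $x'$. Let $\kappa$ be the degree of $\Omega^1(\text{cusps})$ on the complete curve. In formal coordinates, $\psi$ is given on this disc by power series $u_k \in W(\Fbar_p)[[t]]$. By \eqref{E:forms}, some invariant form on $\cG'_{\F_p}$ pulls back to a form vanishing to order at most $\kappa$ at $\bar{x}'$. So some $d\bar{u}_k/dt$ vanishes to order at most $\kappa$. By Weierstrass preparation, this $u_k$ takes each value at most $\kappa+1$ times on the disc. Therefore
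\[
 [K(x):K] \le (\kappa+1) \cdot \#\Xi \cdot \#\Xi'. \qedhere
\]
\end{proof}

\subsection{Reduction to abelian varieties and tori}

We now return to an arbitrary semiabelian variety $G$. The statements of Theorems \ref{T:galois} and~\ref{T:cycles} are unaffected by enlarging $K$, shrinking $C$, or replacing $C$ by a connected finite \'etale cover. The conclusion of the next lemma is preserved by these operations too.

\begin{lemma}
\label{L:reduction}
After enlarging $K$, there exist a finite set $S$ of places and at most two morphisms $\phi_\nu\colon C \to G_\nu$ satisfying {\rm (H2)}, such that each $x \in C_\Gamma$ is an $S$-division point for some $\phi_\nu$.
\end{lemma}

\begin{proof}
Enlarge $K$ so that $G$ and $\phi$ are defined over $K$, the maximal torus of $G$ is split, and all endomorphisms of the abelian quotient of $G$ are defined over $K$. A connected subgroup of $G$ is determined by its maximal torus and its image in the abelian quotient. So every connected subgroup of $G$ is defined over $K$.

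We may also assume that there is a point $o \in C(K)$. Enlarging $K$ and $\Gamma$, we may assume that $\Gamma$ is the division hull of a finitely generated group $\Gamma_0 \le G(K)$ containing $\phi(o)$. Translating $\phi$, we may then assume that $\phi(o)=0$. Choose a finite set $S$ such that $\Gamma_0$ is relatively compact in $G(K_v)$ for every finite $v \notin S$.

Let $B \subset G$ be the connected subgroup generated by $\phi(C)$. Let $G_1$ and $G_2$ be its maximal abelian and toric quotients, and let $\phi_\nu\colon C \to G_\nu$ be the induced maps. We discard $\phi_\nu$ if $G_\nu$ is trivial. The remaining maps satisfy (H2).

Let $x \in C_\Gamma$, with subgroup $H$. Since $\Gamma$ contains all torsion points, we may take $H$ connected. The image $B'$ of $B$ in $G/H$ is a nontrivial closed $K$-subgroup. Some positive multiple $z \in B'(\Qbar)$ of the image of $x$ lies in the image of $\Gamma_0$. So $z \in B'(K)$, and $z$ generates a relatively compact subgroup of $B'(K_v)$ for every finite $v \notin S$.

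The group $B'$ has a $K$-quotient $B''$ that is either a nonzero abelian variety or $\Gm$. In the second case the image of $z$ is a unit outside $S$. Now $B''$ is a quotient of some $G_\nu$. Let $H_\nu$ be the identity component of the kernel. Since $G_\nu/H_\nu \to B''$ is a $K$-isogeny, $H_\nu$ exhibits $x$ as an $S$-division point for $\phi_\nu$.
\end{proof}

\subsection{Algebraic cycles}

\begin{proof}[Proof of Theorem~\ref{T:cycles}]
It suffices to treat cycles of one codimension $i$. We may assume (H1) and the conclusion of Lemma~\ref{L:reduction}. Fix places $v,v' \notin S$ of distinct residue characteristics that are good for each $\phi_\nu$.

Let $x \in C_\Gamma$, and suppose that $Y_x$ has a cycle of codimension $i$ whose class $\gamma$ has infinite monodromy orbit. We claim that the de Rham class of the cycle lies outside $\cV^+_x$. Otherwise the whole orbit of $\gamma$ would lie in $F^0$, because $\cV^+_x \otimes \C$ is stable under monodromy. The orbit would then consist of Hodge classes in a lattice, all of the same length for a polarization. A polarization is definite on Hodge classes, so the orbit would be finite.

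The $p$-adic class of the cycle is fixed by an open subgroup of $\Gal(\Qbar/K(x))$, and the comparison isomorphism respects cycle classes~\cite{FaltingsCrys}. So $x$ is a Tate point at $v$ and at $v'$. By Lemmas \ref{L:reduction} and~\ref{L:degree}, the degree of $x$ is bounded.

Finally, the $p$-adic class has finite orbit under $\Gal(\Qbar/K(x))$ and infinite orbit under $\pi_1^{\et}(C)$. So the image of the former group is not open in the image of the latter. By Theorem~\ref{T:CT}(1) there are only finitely many such $x$.
\end{proof}

\subsection{Abelian schemes}

Let $A \to C$ be an abelian scheme, with a polarization. Let $\WW$ and $\cW$ be its first relative Betti and de Rham cohomology. We apply the preceding theory to the fourth fiber power $Y$ of $A$, with $i=2$. The polarization and the K\"unneth formula make $\End(\End \WW) \simeq \WW^{\otimes 4}(2)$ a direct summand of $\VV$, compatibly in all realizations.

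We may assume (H1), and also that the Zariski closure of the monodromy group of $\WW$ is connected. From now on $\fm \subset \End \WW$ denotes its Lie algebra. It acts on $\VV$, and it preserves $\cV^+_\C$.

At a given place above $p$, the Hodge filtration can be trivial on some factors of $\fm \otimes \Q_p$. We will need a place at which it is nontrivial on a prescribed factor, and this requires some preparation. Write $\fm=\bigoplus \fm_a$ as a sum of $\Q$-simple ideals, and let $k_a$ be the number field $\End_\fm(\fm_a)$. Extend its elements by zero on the orthogonal complement of $\fm_a$ for the trace form, so that $k_a \subset \End(\End \WW)$. These tensors are fixed by every connected group that normalizes $\fm$. By (M1) they are therefore horizontal, and they are Hodge classes at every point.

Hodge classes on abelian varieties are absolute Hodge~\cite{DeligneAH}. So the corresponding horizontal sections of $\End(\End \cW)$ are defined over $\Qbar$. Enlarge $K$ so that they are defined over $K$, and so that $K$ contains all conjugates of each $k_a$. For $\tau\colon k_a \to K$, let $\cM_\tau \subset \End \cW$ be the subbundle on which $k_a$ acts through $\tau$. Its Hodge numbers are constant on $C$. The variation $\fm_a$ has infinite monodromy, so it is not of type $(0,0)$. Hence we can choose $\tau_a\colon k_a \to K$ such that
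\begin{equation}
\label{E:noncompact}
 \text{no fiber of $\cM_{\tau_a}$ is contained in $F^0\End \cW$.}
\end{equation}

\begin{lemma}
\label{L:galois to Tate}
Let $p$ be a prime that splits completely in $K$, such that all places above $p$ are good. If $x \in C(\Qbar)$ is not $p$-Galois generic, then $x$ is a Tate point at some place $v$ above $p$.
\end{lemma}

\begin{proof}
Let $W:=H^1_{\et}(A_x,\Q_p)$, and let $\fg \subset \End W$ be the Lie algebra of the image of $\Gal(\Qbar/K(x))$. By~\cite{Bogomolov}, $\fg$ is also the Lie algebra of the Zariski closure of that image. By~\cite{Faltings}, the representation $W$ is semisimple. So $\fg$ is reductive, and there is a Galois invariant projector $\pi \in \End(\End W)$ with image $\fg$.

The Galois group of $x$ and the geometric fundamental group together generate an open subgroup of $\pi_1^{\et}(C)$. Since $x$ is not $p$-Galois generic, some simple ideal $\fn$ of $\fm \otimes \Q_p$ is not contained in $\fg$. The algebra $\fg$ normalizes $\fm \otimes \Q_p$, and hence $\fn$. Since $p$ splits completely in each $k_a$, the ideal $\fn$ is absolutely simple, and it is the eigenspace for some embedding $\lambda\colon k_a \to \Q_p$. Choose an embedding $K \to \Q_p$ whose composition with $\tau_a$ is $\lambda$, and let $v$ be the corresponding place.

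Let $\iota\colon \Qbar \to \overline{K}_v$ be a $K$-embedding such that $\iota x$ does not reduce to a cusp. We will show that the Tate vector at $\iota x$ defined by $\pi$ lies outside $\cV^+$. Suppose that it lies in $\cV^+$.

Let $B$ be an algebraic closure of $B_{\dR}$. Use the comparison isomorphism to identify $W_B$ with $\cW_{\iota x} \otimes B$. By~\cite{Blasius}, the comparison isomorphism for an abelian variety over $\Qbar$ takes the $p$-adic component of each Hodge class to its de Rham component. Applying this to the elements of $k_a$ identifies $\fn_B$ with the fiber of $\cM_{\tau_a}$ tensored with $B$. In particular, $\fn_B$ preserves $\cV^+_{\iota x} \otimes B$.

Give $W_B$ the $B$-linear extension of the Hodge filtration on $\cW_{\iota x}$. The functor $D_{\dR}$ extends this to an exact tensor filtration on the representations of the Zariski closure of the Galois image. So the filtration is split by a cocharacter $\mu$ of that group over $B$ \cite[IV.2.4]{Saavedra}. The cocharacter grades $\End W_B$ in degrees $-1,0,1$, the subalgebras $\fg_B$ and $\fn_B$ are graded, and $\pi$ has degree $0$. Let $h \in \fg_B$ be the derivative of $\mu$, so that $\ad h$ is multiplication by $k$ in degree $k$. By \eqref{E:noncompact} we have $\fn_B^{-1} \ne 0$.

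Let $X \in \fn_B^{-1}$. Then $X \cdot \pi$ lies in $\cV^+_{\iota x} \otimes B \subset F^0$ and has degree $-1$, so it is zero. This means that $\ad X$ commutes with $\pi$, and so $\ad X$ preserves $\fg_B$. Hence $X=[X,h] \in \fg_B$. Thus $\fn_B^{-1} \subset \fg_B$.

The trace of $\ad h$ on $\fn_B$ is zero, because $\fn_B$ is simple. Its trace on $\fn_B \cap \fg_B$ is zero too, because this is an ideal of the reductive algebra $\fg_B$. So
\[
 \dim(\fn_B^{1} \cap \fg_B)=\dim(\fn_B^{-1} \cap \fg_B)=\dim \fn_B^{-1}=\dim \fn_B^{1},
\]
and $\fn_B^1 \subset \fg_B$. Now $\fn_B^{-1}+[\fn_B^{-1},\fn_B^1]+\fn_B^1$ is a nonzero ideal of $\fn_B$ contained in $\fg_B$. Hence $\fn \subset \fg$, contrary to the choice of $\fn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:galois}]
We may assume that the preparations above have been made and that the conclusion of Lemma~\ref{L:reduction} holds. Choose distinct primes $p,p'$ that split completely in $K$, such that all places above them lie outside $S$ and are good for each $\phi_\nu$.

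Let $x \in C_\Gamma$ be a point that is not Galois generic. By Theorem~\ref{T:CT}(2), it is neither $p$-Galois generic nor $p'$-Galois generic. By Lemma~\ref{L:galois to Tate}, it is a Tate point at some $v \mid p$ and at some $v' \mid p'$. By Lemma~\ref{L:reduction}, it is an $S$-division point for some $\phi_\nu$. There are only finitely many possible triples $(v,v',\nu)$, so Lemma~\ref{L:degree} bounds $[K(x):K]$. Since $x$ is not $p$-Galois generic, Theorem~\ref{T:CT}(1) leaves only finitely many possibilities for $x$.
\end{proof}

\begin{remark}
For $G=\Gm$, both proofs apply to some groups of infinite rank. Once $K$, $p$ and $p'$ have been chosen, one may take for $\Gamma$ the group of all radicals of elements of $K^\times$ that are units above $p$ and $p'$. Indeed, Lemma~\ref{L:degree} does not require $S$ to be finite.
\end{remark}

\end{document}
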